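\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lm}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{As}{Assumption}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sgn}{\operatorname{sign}}

\begin{document}

\title{On Arnold diffusion near a non-convex\\ integrable Hamiltonian system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider smooth time-periodic perturbations of an integrable Hamiltonian $h(p)$ with $n\ge2$ actions. The Hessian of $h$ is non-degenerate and may have any signature. We assume only that no resonance vector is isotropic on an open part of its resonant hypersurface. For every such $h$ we prove Arnold's conjecture in its cusp-generic form: a typical small perturbation has an orbit whose action visits any finitely many prescribed open sets. This was known for convex $h$. The proof has two parts. Generically, the homoclinic orbits to the invariant curves on a normally hyperbolic cylinder carry orbits along the whole cylinder. A path of such cylinders can be chosen so that every strong resonance on it is passed by means of a separatrix map.
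\end{abstract}

\section{Introduction and set-up}

Transverse homoclinic orbits to invariant tori show that a Hamiltonian system is not integrable. It is much harder to tell how far they can transport other orbits. Lerman and Markova \cite{LM} studied a four-dimensional symplectic map with a homoclinic orbit to a 1-elliptic fixed point, and found four transverse homoclinic orbits to each small KAM curve on the center manifold. Such curves are the whiskered tori of Arnold's mechanism \cite{A64}. The main question about this mechanism is Arnold's conjecture \cite{A66}: a typical nearly integrable system with more than two degrees of freedom has orbits connecting any two regions of the action space compatible with the energy. The conjecture does not mention convexity, but the known proofs require it. In this paper we remove that requirement.

Let $n\ge2$, $\T=\R/\Z$, let $B\subset\R^n$ be a closed ball, $h\in C^\infty(B)$ and $\omega=\nabla h$. We study
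$$
H_\eps=h(p)+\eps P(\theta,p,t),\qquad(\theta,p,t)\in\T^n\times B\times\T .
$$
The period map of $H_\eps$ is a $2n$-dimensional symplectic map. This is also the form taken by an autonomous system with $n+1$ degrees of freedom after isoenergetic reduction. We make two assumptions on $h$.

\begin{As}[Non-degeneracy]\label{as1}
$\det h''(p)\ne0$ on $B$.
\end{As}

\begin{As}[No isotropic resonances]\label{as2}
For all $k\in\Z^n\setminus\{0\}$ and $l\in\Z$, one has $h''(p)k\cdot k\ne0$ on a dense subset of the hypersurface $\{p\in\operatorname{int}B:\ k\cdot\omega(p)+l=0\}$.
\end{As}

If Assumption \ref{as2} fails, then $k$ is tangent to an open part of the hypersurface, and $h$ is affine on segments parallel to $k$. So it holds whenever $h$ is not affine on any segment of rational direction. Both assumptions hold for every $h$ with definite Hessian, for almost every quadratic form of each signature, for $p_1^2-2p_2^2$, and for $p_1^2+p_2^3$ away from $p_2=0$.

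Our main result is the following. In it $r_0$ is an absolute constant dictated by Moser's twist theorem, and $C^r=C^r(\T^n\times B\times\T)$.

\begin{Th}\label{main}
Let $h$ satisfy Assumptions \ref{as1} and \ref{as2}, let $r_0\le r\le\infty$, and let $B_1,\dots,B_s$ be non-empty open subsets of $B$. There is a lower semicontinuous function $\eps_0:C^r\to[0,1]$, positive on an open dense set, with the following property. For every $\eps>0$, the set of those $P$ for which $H_\eps$ has an orbit in $\operatorname{int}B$ with
$$
p(t_1)\in B_1,\ \dots,\ p(t_s)\in B_s,\qquad t_1<\dots<t_s,
$$
is open, and it is dense in $\{P:\ \eps_0(P)>\eps\}$.
\end{Th}

This is genericity in Mather's cusp sense. By the Kuratowski--Ulam theorem, for a generic $P$ the conclusion holds for an open dense set of $\eps\in(0,\eps_0(P))$. Given $\rho>0$, one may take for the $B_i$ small balls around a fine net of non-resonant actions. After decreasing $\eps_0$, the orbit is then $\rho$-dense in the whole phase space.

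We now describe earlier work. For convex $h$ and $n=2$ the theorem was announced by Mather \cite{Mat}. It was proved, in the time-periodic or autonomous setting, by Kaloshin and Zhang \cite{KZ}, Cheng \cite{Ch} and Marco \cite{Mar}. For convex $h$ in higher dimension, Bernard, Kaloshin and Zhang \cite{BKZ} obtained a drift of length independent of $\eps$, and Cheng and Xue \cite{CX} obtained the global statement. These works rest on Mather's variational method \cite{Be08,CY}, or on minimizing orbits of the mechanical systems at double resonances. Neither tool is available for an indefinite Hessian, and the introduction of \cite{KZ} lists the global non-convex problem as open. Isotropic resonances give rise to a different, fast instability \cite{BK}, which we do not consider. We also do not prescribe the resonances followed by the orbit, as \cite{KZ} does, and we need perturbations that depend on $p$, which \cite{CX} does not.

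The proof starts from the observation that the resonant path may depend on $P$. We approximate $P$ by a trigonometric polynomial, which has finitely many resonant hypersurfaces. We choose a path crossing them and add a much smaller potential, which creates normally hyperbolic cylinders along the path. This structure survives under all nearby perturbations, uniformly in $\eps$, as in \cite{Be10}. The main new step is Proposition \ref{vertex}, which connects two cylinders through a strong resonance in any dimension and signature. It uses a separatrix map (compare \cite{Tr}) and an autonomous transition chain. A chain of this kind plays a related role in \cite{CX}.

Sections \ref{s2}--\ref{s4} treat the drift along one cylinder, without convexity and without any lower bound on the splitting. They combine several known ideas. The use of Birkhoff's theorem comes from \cite{Moe,LC,GM,GT}, and the use of Poincar\'e recurrence from \cite{GT,GLS}. The H\"older parametrization of invariant curves is due to \cite{CY}. Lemma \ref{potential} extends the equal-area argument of \cite{LM} to Lipschitz curves. Section \ref{s5} treats strong resonances and Section \ref{s6} proves the theorem. Auxiliary statements are collected in the Appendices.

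\section{Periodic orbits with a loop and their perturbations}\label{s2}

Let $K$ be a smooth autonomous Hamiltonian on a cotangent bundle of dimension $2n$.

\begin{Def}\label{looped}
A periodic orbit $O$ of $K$ is \emph{looped} if the following holds.

(a) It is hyperbolic in its energy level, and the derivative of the period with respect to the energy along its continuation is not zero.

(b) The energy level contains a cross-section away from $O$, a product of $\T$ and balls in symplectic coordinates $(\vartheta,w;y,v)$, where $\vartheta\in\T$ and $w,v\in\R^{n-2}$. In it, pieces of $W^u(O)$ and $W^s(O)$ are graphs $(y,v)=(y^{u,s},v^{u,s})(\vartheta,w)$ over $\T\times\{|w|\le\rho\}$. Backward orbits of the first piece and forward orbits of the second do not return to the section. In both whiskers the $\vartheta$-circle is homotopic to $O$.

(c) At $w=0$ one has $v^u=v^s$, and $\partial_w(v^u-v^s)$ is invertible.
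\end{Def}

Nothing is required of $y^u-y^s$, which may vanish identically. For $n=2$ the variables $w,v$ are absent.

A \emph{link} is the continuation of a looped orbit over a short closed energy interval $\cJ$. It is a cylinder with action-angle variables $(\phi,J)$ and frequency $\Omega(J)$, where $\Omega\ne0$ and $\Omega'\ne0$. We take $\rho$ so small that $w\mapsto v^u-v^s$ is $C^1$-close to its linear part, and then shorten $\cJ$. Extend the section to a hypersurface $\Pi_0$ transverse to the flow, and extend the coordinates to be constant along the characteristics of $\Pi_0$. Then $(\vartheta,w,y,v,K)$ are coordinates on $\Pi_0$, and the symplectic form restricts to $dy\wedge d\vartheta+dv\wedge dw$.

We consider smooth perturbations
\begin{equation}\label{pert}
H=K+R(\cdot,t),\qquad\sup_t\|R(\cdot,t)\|_{C^{r_0}}<\eta .
\end{equation}
No bound on $\partial_tR$ is assumed. We lift $\phi$ and $\vartheta$ to $\R$, and let $H$ be defined on the quotient by the two shifts
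\begin{equation}\label{shifts}
(\phi,\vartheta,t)\mapsto(\phi+L,\vartheta+L,t),\qquad
(\phi,\vartheta,t)\mapsto(\phi+a,\vartheta+a,t+\tau).
\end{equation}
Here $L$ is a positive integer and $0<\tau\le1$. The number $a$ is an integer, or any real number if $K$ and $\Pi_0$ are invariant under a circle action shifting $\phi$ and $\vartheta$. In Sections \ref{s2}--\ref{s4}, $o(1)$ tends to zero with $\eta$. \emph{All thresholds for $\eta$ are independent of $a$ and $\tau$, and are uniform on compact families of links.}

Cut $R$ off, as a function of $K$, outside a neighborhood of $\cJ$. By Appendix \ref{nhim}, the resulting system has an invariant manifold $\hat\Lambda$ with coordinates $(\phi,J,t)$. Its stable and unstable manifolds $W^{s,u}$ are fibered by projections $\pi^{s,u}$ onto $\hat\Lambda$. The return map $f$ of the slice $t=0$ of $\hat\Lambda$ is an exact area-preserving twist map. By a \emph{torus} we mean the suspension of an essential invariant curve of $f$, provided that it lies in $\{K\in\cJ\}$. A \emph{KAM torus} is a minimal torus accumulated by other tori from both sides.

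\begin{Lm}\label{inner}
For small $\eta$ the following holds.

(i) Every torus is a graph $J=\gamma(\phi,t)$ with Lipschitz constant $o(1)$.

(ii) Every subinterval of $\cJ$ of a length fixed in advance contains a KAM torus.

(iii) There is a totally ordered family $\mathcal F$ of tori such that every torus lies in the union of two members of $\mathcal F$. In the uniform norm, the members of $\mathcal F$ are a $\frac12$-H\"older function of the area below them.
\end{Lm}
{\bf Proof}. (i) By Birkhoff's theorem \cite{He,KH}, each time slice of a torus is a graph. For two orbits on the torus, the ratio $u=\delta\phi/\delta J$ of the differences of their coordinates satisfies $\dot u=b(t)+o(1)(1+u^2)$, where $b(t)$ is a mean value of $\Omega'$. If $|u|$ were ever below a given constant, then for small $\eta$ it would reach zero in forward or backward time. This contradicts the graph property. The bound in $t$ follows from invariance.

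(ii) The iterate $f^{[1/\tau]}$ is close to an integrable twist map. Moser's theorem \cite{Mos} gives uncountably many minimal invariant curves of this iterate in each subinterval. By exactness each of them meets its $f$-image, and so equals it. Parametrize them by area. All but countably many are then two-sided limits of the others.

(iii) Curves with different rotation numbers are disjoint and are ordered by these numbers. Orbits on invariant graphs are action minimizing. The minimizing orbits of one rotation number form at most two totally ordered families \cite{Ban}. Hence each vertical meets the union of the curves with a given rotation number in at most two points. These lie on the upper and lower envelopes of the curves, which are again invariant. Let $\mathcal F$ consist of all such envelopes. For ordered graphs with bounded Lipschitz constants, the area between them is at least a constant times the square of their uniform distance. $\blacksquare$

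Let $\Pi$ be the product of $\Pi_0$ and time, modulo (\ref{shifts}), and write $x=(\vartheta,t)$. The point $x$ ranges over a two-dimensional torus. We denote by $W^{u,s}\cap\Pi$ only the continuations of the pieces in Definition \ref{looped}. They are graphs
$$
(y,v)=Y^{u,s}(x,w,K),
$$
$C^1$-close to the unperturbed ones. We put
$$
(\Delta,\Delta')=(y,v)-Y^s(x,w,K)\in\R\times\R^{n-2}.
$$
The unstable fibers of the points of one orbit in $\hat\Lambda$ cut out a \emph{leaf} of $W^u\cap\Pi$. On the cover, a leaf is a graph over $(\vartheta,w)$, because $\Omega\neq0$. By (c), the equation $\Delta'=0$ defines in each leaf a curve parametrized by $\vartheta$. We call it a \emph{leaf curve}.

For $R=0$ the $J$-component of $\pi^{u,s}$ is a function of $K$. So by Lemma \ref{inner}(i) the whiskers of a torus $\gamma$ are given in $W^{u,s}\cap\Pi$ by equations $K=K_\gamma^{u,s}(x,w)$ with Lipschitz constants $o(1)$. For a point of $W^s\cap\Pi$, the sign of $K-K^s_\gamma$ tells on which side of $\gamma$ its $\pi^s$-image lies.

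Replace $K$ by the coordinate $e=-H$. The Poincar\'e--Cartan form $\alpha$ restricts to $\Pi$ as $y\,d\vartheta+e\,dt+v\,dw$ plus a closed form. The two whiskers become graphs of Lipschitz 1-forms $\alpha_\gamma^u,\alpha_\gamma^s$ in $(x,w)$. For two tori $\gamma,\gamma'$ and each $x$, condition (c) gives a unique $w$ at which the $dw$-component of $\alpha^u_\gamma-\alpha^s_{\gamma'}$ vanishes. Let $F_{\gamma\gamma'}(x)\in\R^2$ be the $dx$-component there. It is Lipschitz in $x$, and in $\gamma,\gamma'$ for the uniform norm. Its zeros correspond to the intersections of the whiskers.

\begin{Lm}\label{potential}
For every torus $\gamma$ there is a function $\Psi$ of class $C^{1,1}$ on the $x$-torus such that $F_{\gamma\gamma}=d\Psi$.
\end{Lm}
{\bf Proof}. Vectors tangent to unstable fibers contract exponentially in backward time, faster than other vectors tangent to $W^u$ can grow. So they lie in the kernel of $d\alpha|_{W^u}$ (see also \cite{DLS}). Hence $\alpha-(\pi^u)^*\alpha$ is closed on $W^u$. It vanishes on $\hat\Lambda$, so it is exact. The same holds on $W^s$.

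The torus $\gamma$ is filled with orbits, so the integral of $\alpha$ over a Lipschitz loop in $\gamma$ depends only on its homotopy class. Lift a loop in $(x,w)$ to the two whiskers. By (b), the projections of the lifts to $\gamma$ are homotopic. Therefore $\alpha_\gamma^u-\alpha^s_\gamma$ is the differential of a $C^{1,1}$ function. Restricting this function to the Lipschitz graph where its $w$-derivative vanishes gives $\Psi$. $\blacksquare$

\section{Genericity conditions}\label{s3}

A \emph{comb} is a set of five disjoint parallel segments, its teeth, in the $(\vartheta,t)$-plane. The teeth have rational endpoints, are parallel to a coordinate axis, and lie in a rectangle that embeds in the $x$-torus. We impose two conditions.

\begin{itemize}
\item[(G1)] There are no torus $\gamma$ and comb such that $F_{\gamma\gamma}$ has a zero on every tooth.
\item[(G2)] No leaf of an orbit lying on a torus meets $W^s\cap\Pi$ over every tooth of a comb with teeth $\vartheta=\mathrm{const}$.
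\end{itemize}

By (G1), the zero set of each $F_{\gamma\gamma}$ is totally disconnected. By (G2), $\Delta$ does not vanish identically on any arc of a leaf curve in the whisker of a torus.

\begin{Lm}\label{generic}
For a given comb, the failure of (G1) or (G2) is a closed condition on $H$. It can be removed by an arbitrarily $C^\infty$-small perturbation supported near $\Pi$. Hence (G1) and (G2) hold on a residual set.
\end{Lm}
{\bf Proof}. Closedness follows from the continuous dependence of the invariant manifolds on $H$ and from the uniform Lipschitz bound on tori.

Let $\zeta(x)$ be a small smooth function. Take symplectic flow-box coordinates for $H+e$ based on $\Pi$. Add to $H+e$ the product of $-\zeta$ and a bump function of the flow time, with integral one and support just before $\Pi$. Cut this term off away from the pieces of whiskers in use. The zero level of the sum is $e=-H'$, where $H'$ is close to $H$. By the non-return property in (b), the manifold $\hat\Lambda$, its dynamics and $W^s\cap\Pi$ do not change. Each leaf of $W^u\cap\Pi$ is translated by $(y,e)\mapsto(y,e)+d\zeta(x)$.

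Choose $\zeta$ to depend linearly on $(a_1,\dots,a_5)\in\R^{10}$, with $d\zeta=a_i$ near the $i$-th tooth. Suppose that (G1) fails for $H'$ and this comb. By Lemma \ref{inner}(iii), there are $\gamma_1,\gamma_2\in\mathcal F$ and points $x_i$ on the teeth such that each $-a_i$ is one of the four vectors $F_{\gamma_j\gamma_k}(x_i)$. These vectors are $\frac12$-H\"older in two area parameters and Lipschitz in the five positions $x_i$. So the bad parameters form a set of dimension at most $2\cdot2+5<10$.

For (G2), take $d\zeta=a_i\,d\vartheta$ near the tooth $\vartheta=\vartheta_i$, with $a_i\in\R$. The leaves are labelled by points $z$ of a surface. On the translated leaf, at $\vartheta=\vartheta_i$, the Jacobian of $(\Delta,\Delta')$ with respect to $(a_i,w)$ is invertible by (c). So at an intersection each $a_i$ is locally a $C^1$ function of $z$. The bad parameters form a set of dimension at most two in $\R^5$.

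There are countably many combs, and the lemma follows. $\blacksquare$

\section{Homoclinic orbits to invariant curves and drift}\label{s4}

Fix two KAM tori near the ends of $\cJ$, and let $\Lambda$ be the closed region between them. It is invariant for the system without cut-off. Let $\cA$ be an open, forward invariant subset of the extended phase space. Denote by $D$ the set of interior points of $\Lambda$ whose stable fibers meet $\cA$, and put $\cX=\overline D$. The set $D$ is open and forward invariant. The flow on $\Lambda$ preserves a finite volume, so recurrent points are dense in $D$, and $\cX$ is invariant.

\begin{Lm}\label{discs}
If $z\in\cX$, then each compact disc in the unstable fiber of $z$ is a $C^1$-limit of discs contained in $\cA$.
\end{Lm}
{\bf Proof}. Let $z\in D$ be recurrent. Take a small disc in $\cA$ transverse to $W^s$ at a point of the stable fiber of $z$. By the inclination lemma, its images at the return times of $z$ contain discs converging to the local unstable fiber of $z$. The statement extends to $\cX$ by continuity of the fibers, and to global fibers by invariance. $\blacksquare$

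We say that $\cA$ \emph{covers} the link if $\cX$ contains all KAM tori in $\Lambda$.

\begin{Prop}\label{drift}
Assume (G1) and (G2). If $\cX$ contains a compact subset of the interior of $\Lambda$ that separates the two boundary tori, then $\cA$ covers the link.
\end{Prop}
{\bf Proof}. In the slice $t=0$, some component $C$ of $\cX$ separates the two ends of $\hat\Lambda$ and meets the interior of $\Lambda$. By exactness $f(C)$ meets $C$, so $f(C)=C$. The component of the complement of $C$ containing the upper end is an invariant open annulus. By Birkhoff's theorem \cite{He,KH}, its frontier is a Lipschitz graph $\gamma\subset C$.

We claim that $\gamma$ is the upper boundary of $\Lambda$. The same argument then applies below. Thus $C$ meets every KAM torus, and by minimality $\cX$ contains them all.

Suppose the claim is false. The boundary tori are minimal, so $\gamma$ lies in the interior of $\Lambda$. We shall find a continuum in $\cX$ with points on both sides of $\gamma$.

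Let $\Psi$ be the function of Lemma \ref{potential}, and let $x_0$ be a point of its maximum. By (G1), the component of $\{\Psi\ge c\}$ containing $x_0$ shrinks to $x_0$ as $c\to\max\Psi$. The critical values of a $C^{1,1}$ function on a surface have measure zero \cite{Bat}. So there are arbitrarily small discs $\cD\ni x_0$ bounded by regular level curves of $\Psi$. The degree of $d\Psi$ on $\partial\cD$ is one.

Regard $\Delta,\Delta'$ as functions of $(x,w)$ on the unstable whisker of $\gamma$, and put $\Theta=K_\gamma^u-K_\gamma^s$. The difference of the $(y,v)$-coordinates of the two whiskers is $(\Delta,\Delta')$ plus $\Theta$ times a mean value of $\partial_KY^s$. The difference of their $e$-coordinates is $-\Theta$ plus a linear combination of $\Theta,\Delta,\Delta'$ with coefficients $o(1)$. Thus $\alpha^u_\gamma-\alpha^s_\gamma$ is obtained from $(\Delta,\Theta,\Delta')$ by a continuous invertible matrix. The two maps therefore have the same degree, up to sign, on $\cD\times\{|w|\le\rho\}$. For each of them the last component is a homeomorphism in $w$, and can be eliminated. It follows that $(\Delta,\Theta)$ has degree $\pm1$ over $\partial\cD$ on the surface
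$$
\Sigma=W^u(\gamma)\cap\Pi\cap\{\Delta'=0\}.
$$
This surface is a graph over $x$ and is foliated by leaf curves.

By (G2), the zero set of $\Delta$ in $\Sigma$ is nowhere dense. Lemma \ref{planar} gives a continuum
$$
Z\subset\overline{\{\Delta>0\}}\cap\overline{\{\Delta<0\}}\subset\Sigma
$$
over $\cD$, on which $\Theta$ takes both signs. It lies in $W^s$. If $\cD$ is small, $\pi^s(Z)$ lies in the interior of $\Lambda$.

We show that $\pi^s(Z)\subset\cX$. Take a small foliation box of $\Sigma$ around a point of $Z$. By (G2), on each plaque $\Delta$ is positive somewhere or negative somewhere. Each of these properties defines a non-empty open set of plaques, and the plaques form an interval. So $\Delta$ takes both signs on some plaque. Take an arc of this plaque between points of opposite sign, and thicken it slightly in $w$ inside its leaf. On the resulting disc $(\Delta,\Delta')$ has degree $\pm1$. This disc is the image of a piece of the unstable fiber of a point of $\gamma\subset\cX$ under projection along the flow. By Lemma \ref{discs}, it is a limit of discs in $\cA\cap\Pi$. These also have non-zero degree, so they meet $W^s$, and the $\pi^s$-images of the intersections belong to $D$. The box was arbitrarily small, which proves the inclusion.

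Carry $\pi^s(Z)$ along the flow to $t=0$. We obtain a continuum in $\cX$ with points on both sides of $\gamma$. It meets $\gamma$, so it lies in $C$. But $C$ has no points above $\gamma$. $\blacksquare$

\begin{Lm}\label{pass}
Let $\cA$ cover one link, and let a second link satisfy (G1) and (G2). Then $\cA$ covers the second link in each of the following cases.

(i) Some interior KAM torus of the first region $\Lambda$ lies in the interior of the second region $\Lambda'$ and separates its boundary tori.

(ii) Both links belong to the same $K$, which has a heteroclinic orbit from an interior periodic orbit of the first to an interior periodic orbit of the second, transverse in the energy level. Moreover, $R$ is periodic in $t$, (\ref{pert}) holds near this orbit, and $\eta$ is small.
\end{Lm}
{\bf Proof}. (i) Call the torus $\gamma$. Points of $D$ near $\gamma$ remain near it, being confined by other tori. So $\cA$ contains forward orbits staying arbitrarily close to $\gamma$. By Appendix \ref{nhim}, they lie on stable fibers of points of $\Lambda'$ near $\gamma$. Thus the set $\cX'$ of the second link meets $\gamma$, and contains it by minimality. Apply Proposition \ref{drift}.

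(ii) For $R=0$, the unstable fiber of a point of the first periodic orbit meets $W^s(\Lambda')$ transversely at a point of the heteroclinic orbit. Indeed, the tangent spaces of the two whiskers share only the flow direction, and the fiber is transverse to it. This intersection persists, uniformly in $t$.

Take a KAM torus close to the first orbit and the curve $\phi=0$ on it, parametrized by $t$. Apply $\pi^s$ to the intersection points on the fibers of this curve. By Lemma \ref{discs} we get a curve $c\subset\cX'$. It is periodic in $t$, and $(\phi,J)$ is almost constant along it. Since $\dot\phi\ne0$, the cover of $\Lambda'$ in which $\phi$ is real projects along the flow onto the annulus $\phi=0$. There $c$ becomes an essential loop. Hence every path between the boundary tori meets the orbit of $c$. The closure of this orbit lies between two interior KAM tori, so Proposition \ref{drift} applies. $\blacksquare$

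\section{Passage through a strong resonance}\label{s5}

Let $A$ be a non-degenerate symmetric matrix, $g$ the bilinear form with matrix $A^{-1}$, and $\Gamma\subset\R^n$ a lattice. In this section we study
\begin{equation}\label{slow}
K=\tfrac12AY\cdot Y+U(Q)+W(Q),\qquad Q\in\R^n/\Gamma .
\end{equation}
A \emph{wall} consists of a primitive vector $k$ of the dual lattice with $Ak\cdot k\neq0$, and a smooth function $U$ of $k\cdot Q$ mod $1$ such that $(Ak\cdot k)U$ has a unique global maximum, which is non-degenerate. Denote by $\beta(u)$ the $g$-orthogonal projection of a vector $u$ to $\ker k$. We call $u$ \emph{oblique} if $k\cdot u\ne0$ and $g(u,u)\,g(\beta(u),\beta(u))>0$.

Fix a smooth function $V$ on $\R$ such that
$$
V=-\tfrac12q^2\ \text{ on }[-\tfrac14,3],\qquad -\tfrac14\le V<0\ \text{ on }(-1,0),\qquad V(-1)=0>V'(-1).
$$
Let $u\in\Gamma$ be primitive, with $g(u,u)\ne0$. A \emph{well along $u$} is a function
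$$
\cV=\sum_{j=1}^{n-1}\sigma_jV(q_j),\qquad\sigma_j=\sgn(A\,dq_j\cdot dq_j).
$$
Here the $q_j$ are independent affine functions, constant along $u$, with $A$-orthogonal differentials. The formula holds for $|q_j|\le3$. The function is cut off inside the \emph{tube} $|q_j|\le4$, which must be an embedded neighborhood of the closed line $q=0$ in $\R^n/\Gamma$.

\begin{Prop}\label{vertex}
Let $u_+,u_-$ be non-parallel primitive vectors of $\Gamma$. Assume one of the following.

(I) A wall is given, both vectors are oblique, and $\beta(u_\pm)$ lie in the same component of $\{\beta\in\ker k:\ g(\beta,\beta)\ne0\}$.

(II) $g(u_+,u_-)\ne0$, and either $g$ is definite or $g(u_+,u_+)\,g(u_-,u_-)<0$. In this case a wall with $k\cdot u_\pm\ne0$ is part of the conclusion.

Then there are wells $\cV_\pm$ along $u_\pm$, and functions $\chi_\pm\ge0$ on their tubes with constant positive averages along $u_\pm$, such that each product $\chi_\pm\cV_\pm$ vanishes near the other tube and the following holds. For some arbitrarily small $\delta_\pm>0$, system (\ref{slow}) with $W=\delta_+\chi_+\cV_++\delta_-\chi_-\cV_-$ has two continuous families of looped orbits $O^\pm_E$, $E\ge E_\pm$, with two properties.

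(a) As $E\to\infty$, the orbit $O_E^\pm$ tends to the axis of its tube. Its velocity differs by a quantity tending to zero from a constant positive multiple of $u_\pm$, and this multiple tends to infinity.

(b) There is a heteroclinic orbit from $O^+_{E_+}$ to $O^-_{E_-}$, transverse in the energy level.

In case (II), $U$ is an arbitrarily small multiple of a fixed function.
\end{Prop}

The proof takes the rest of this section.

\subsection{The return map}

Changing the signs of $A,U,W$ together does not change the equation for $Q$. So we assume $Ak\cdot k>0$. In orthogonal coordinates $Q=(x,\psi)$, $Y=(\xi,I)$, with $\ker k=\{x=0\}$, we have
$$
K=E+\tfrac12CI\cdot I+W,\qquad E=\tfrac12\xi^2+U(x).
$$
We normalize $\max U=0$ and $U(0)=\min U$. The value of $K$ is denoted by $\cE$.

Choose points $o_\pm$ on the subtorus $x=0$ so that neither lies on the closed line through the other in the direction $u_\mp$. These lines will be the axes. After a dilation of $Q$ and time, tubes of any fixed radius around them are embedded, and each stays far from the other base point.

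We first treat $u=u_+$. Choose the coordinates $\psi=(\psi_1,w)$ with origin at $o_+$ so that
$$
u=(X,b,0),\quad X,b>0,\qquad C=\operatorname{diag}(c,\sigma_2,\dots,\sigma_{n-1}),\quad c,\sigma_j=\pm1 .
$$
Obliqueness means that $c=1$ or $b>X$. Define the well by
$$
q_1=\sigma_1(\psi_1-bx/X),\qquad\sigma_1=\sgn(c+b^2/X^2),\qquad(q_2,\dots,q_{n-1})=w .
$$
Let $\chi(x)\ge0$ have integral one and narrow support near $x=0$, once in each period $X$. Put $W=\delta\chi\cV$.

The subspace where $w$ and its momentum vanish is invariant. We work in it for now, and write $I$ for the momentum of $\psi_1$. Set
$$
T(E)=\int_0^X\frac{dx}{\sqrt{2(E-U(x))}},\qquad E>0 .
$$
Then $T'<0$, and $|T'|\ge T^3/X^2$ by H\"older's inequality. As $E\to0$ we have $T'\sim-a_0/E$ and $T\sim a_0\log(1/E)$, with $a_0>0$.

For $W=0$, the passage from $x=0$ to $x=X$, followed by translation by $-u$, adds to $\psi_1$ the quantity
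$$
\Phi(I)=cI\,T(\cE-cI^2/2)-b,\qquad\Phi'=cT+I^2|T'| .
$$
We parametrize the resonant orbits $\Phi=0$ by their value $E_*$ of $E$:
$$
I_*=\frac{cb}{T(E_*)},\qquad\cE=E_*+\frac c2I_*^2,\qquad m=\Phi'(I_*)=T\Big(c+b^2\frac{|T'|}{T^3}\Big).
$$
Note that $d\cE/dE_*=cm/T$. For every $E_*$, the resonant orbit through $o_+$ meets the subtorus $x=0$ at the same points as the axis does. Therefore the orbits near it considered below do not meet the second potential, which is supported near $o_-$.

If $E_*>1$, we rescale the momenta to make $E_*=1$. This divides $U$ and $\delta$ by $E_*$. All estimates may thus be made for $E_*\le1$, in a compact family of systems.

On the support of $\chi$ the velocity $\xi$ is bounded away from zero, even for $E$ near zero, and we can use $x$ as time. It follows that the return map is a kick followed by the unperturbed passage. The kick is $O(\delta)$ in $C^1$ as a function of $(\psi,I,\cE)$, and so is its effect on the return time. It changes $I$ by
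$$
-\kappa\,(V'(q_1)+r),\qquad\kappa=\delta\big/\sqrt{2(E_*-U(0))}.
$$
For $I$ near $I_*$, the term $r$ and its $q_1$-derivative are as small as we wish, provided that $\delta\max\chi$ is small and the support of $\chi$ is narrow, also compared with the period of $U$. These estimates use no derivatives in $x$.

Put $q=q_1$ and
$$
\lambda=\sqrt{\kappa/|m|},\qquad\nu=\sqrt{\kappa|m|},\qquad I=I_*+\lambda z,\qquad G(z)=\sigma_1\Phi(I)/\nu .
$$
The return map becomes
\begin{equation}\label{map}
\bar z=z-\nu\,(V'(q)+r_1),\qquad\bar q=q+\nu\,(G(\bar z)+r_2).
\end{equation}
In the two limits below, $|m|$ is bounded away from zero and $\lambda\to0$. Hence $\delta/\nu\to0$, and $r_1,r_2$ are $C^1$-small functions of $(q,z)$.

\begin{Lm}\label{limits}
Consider either of the following limits.

(A) The vector $u$ is oblique, $\delta\to0$, and $E_+=\delta/(a_0\sqrt{-2U(0)})$.

(B) $c=-1$ and $b\to0$. The number $E_+$ is the small root of $ET^2(E)=3b^2/8$, and $\delta$ is chosen so that $\lambda=|I_*|/2$ at $E_*=E_+$.

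Then, uniformly in $E_*\ge E_+$, the number $\sigma_1m$ is bounded below by a positive constant and $\lambda,\nu\to0$. On compact subsets of $z<1$, the function $G$ approaches in $C^1$ the family
$$
G_\mu(z)=-\mu^{-1}\log(1-\mu z),\quad0<\mu\le1,\qquad G_0(z)=z .
$$
For $E_*=E_+$, the function $E$ vanishes at a point $z_0\to1$, and $|G'(z)|\le\mathrm{const}/(z_0-z)$ on $[0,z_0)$. At this energy $\cE$ tends to zero and has the sign of $c$.
\end{Lm}
{\bf Proof}. We have $G(0)=0$, $G'=\sigma_1\Phi'/|m|$ and
$$
E=E_*-|I_*|\lambda z-c\lambda^2z^2/2 .
$$
It suffices to consider sequences along which $E_*$ either stays away from zero or tends to zero.

(A) Here $\sigma_1=1$ and $m\ge T(c+b^2/X^2)>0$. If $E_*$ stays away from zero, then $\lambda,\nu\to0$ and $G'\to1$. Let $E_*\to0$ and $E_+/E_*\to\mu^2$. Then $m\sim a_0I_*^2/E_*$, and
$$
\nu=O(|I_*|)\to0,\qquad\lambda/|I_*|\to0,\qquad|I_*|\lambda/E_*\to\mu .
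$$
So $E/E_*\to1-\mu z$. The term $I^2|T'|$ dominates in $\Phi'$, whence $G'\to1/(1-\mu z)$. Also $\cE\sim cI_*^2/2$.

(B) Here $\sigma_1=-1$. The ratio $I_*^2/E_*=b^2/(E_*T^2)$ is at most $8/3$, and tends to zero if $E_*$ stays away from zero. The ratio $E|T'|/T$ is bounded and tends to zero with $E$. Hence $m/T\to-1$. Since $\kappa T$ decreases with $E_*$, we get $\lambda\le(\frac12+o(1))|I_*|$ and $\nu=O(b)$. So on compact subsets of $z<1$ the ratio $E/E_*$ stays in a compact subset of $(0,\infty)$, and it tends to one unless $E_*\to0$. In both cases $T(E)/T(E_*)\to1$ and $I^2|T'|/T\to0$. Thus $G'\to1$. At $E_*=E_+$ we have $E=I_*^2(1-z)(3-z)/8$ and $\cE=-I_*^2/8$.

In both limits, for $E_*=E_+$ the function $E$ is comparable to $E_*(z_0-z)$. The bound on $G'$ then follows from $|T'|\le\mathrm{const}/E$. $\blacksquare$

\subsection{The family of looped orbits}

The vector field $\dot q=G_\mu(z)$, $\dot z=-V'(q)$ has the Hamiltonian $\int_0^zG_\mu+V(q)$ and a saddle at the origin. Its separatrices in $q<0$ form a loop. Since $\int_0^zG_\mu\ge z^2/2$ for $z\ge0$, the loop lies in $z\le1/\sqrt2$. By Lemmas \ref{limits} and \ref{flow}, map (\ref{map}) has a saddle fixed point for every $E_*\ge E_+$. We check that the corresponding periodic orbit $O^+_{E_*}$ is looped.

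In the remaining directions the variational equation is $\ddot w=\delta\chi(x(t))w$. So the orbit is hyperbolic. Along its whiskers, non-zero solutions decaying in the past satisfy $w_j\dot w_j>0$, and those decaying in the future satisfy $w_j\dot w_j<0$. Thus both whiskers are graphs in these directions, with slopes of opposite signs.

The annulus of Lemma \ref{flow} is a space of orbit segments. A smooth choice of a point on each segment realizes it as a cross-section. Its $\vartheta$-circles are homotopic to the periodic orbit in both whiskers, with the same orientation. The relevant half-orbits follow the loop to the saddle and do not return. Adding $w$ and its momentum, we obtain (b) and (c) of Definition \ref{looped}.

Let $\mathcal T$ be the period of the orbit. At the fixed point the change of $I$ vanishes, and this determines $q$ as a function of $(I,\cE)$ with bounded derivatives. Therefore
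$$
cI\,\mathcal T=b+O(\delta),\qquad\mathcal T=T(\cE-cI^2/2)+O(\delta),
$$
with errors estimated in $C^1$ as functions of $(I,\cE)$. Suppose $d\mathcal T/d\cE=0$. The first equation gives $dI/d\cE=O(\delta)$, and then the second gives $T'=O(\delta)$. This is impossible for $E_*\le1$. So the orbit is looped.

Finally, let $E_*\to\infty$ with $\delta$ and $\chi$ fixed, and return to the unscaled momenta. The resonant orbits become straight lines parallel to $u$, along which $q$ is constant. So $r\to0$, and $q\to0$ at the fixed point. The fixed point equation $\Phi(I)=O(\delta/E_*)$ gives $I-I_*=O(E_*^{-1/2})$, and the oscillation of the velocity has the same order. This proves property (a).

\subsection{Reaching the separatrix}

\begin{Lm}\label{reach}
For $E_*=E_+$, the unstable manifold of $O^+_{E_+}$ contains, just after a kick, a disc which is a graph $\psi=\psi_0(I)$ over a neighborhood of a point $I_+\in\R^{n-1}$. At this point $E=0$, and $CI_+$ is a positive multiple of $\beta(u)$.
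\end{Lm}
{\bf Proof}. Fix a small $\epsilon_1>0$. Up to $z=1-\epsilon_1$, the right unstable branch of (\ref{map}) is $C^1$-close to the curve $q^2/2=\int_0^zG_\mu$. On this curve, at $z=1-\epsilon_1$, we have $1-\epsilon_1\le q\le\sqrt2$. Its tangent vector with $dz=1$ has $|dq|=O(\log(1/\epsilon_1))$.

Continue the branch as long as $\frac34<q<2$ and $\bar z<z_0$. Each step increases $z$ by at least $\nu/2$. Take a point of the continued branch, and number the preceding passages backwards from it by $j=1,2,\dots$, until $z\le1-\epsilon_1$. There are $O(\epsilon_1/\nu)$ of them. During the $j$-th one $z_0-z\ge j\nu/2$, so Lemma \ref{limits} gives
$$
|G|=O\big(\log(1/j\nu)\big),\qquad\nu|G'|=O(1/j).
$$
The total change of $q$ is therefore $O(\epsilon_1\log(1/\epsilon_1))$, and $q$ cannot reach $\frac34$ or $2$. So the branch reaches $\bar z=z_0$.

Now differentiate (\ref{map}) along this orbit. As long as $|dz|\le2$, the second estimate above gives $|dq|=O(\log(1/j\nu))$ after the $j$-th passage. Hence the total change of $dz$ is also $O(\epsilon_1\log(1/\epsilon_1))$. Thus $d\bar z\ne0$ at the end. In the $w$-directions the slope of the unstable manifold is non-zero, as shown above. This gives the graph property. The value of $I$ at $z_0$ is asymptotic to $I_*$ in limit (A) and equals $I_*/2$ in limit (B). This gives the last assertion. $\blacksquare$

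\subsection{The heteroclinic orbit}

Consider case (I). Apply the construction above, in limit (A), to $u_+$ at $o_+$ and to $-u_-$ at $o_-$. Reverse the time in the second family. We obtain both families $O^\pm_E$. Just before a kick, the stable manifold of $O^-_{E_-}$ contains a graph over a neighborhood of a point $I_-$, where $E=0$ and $CI_-$ is a positive multiple of $\beta(u_-)$.

The energies of the two initial orbits depend continuously on $\delta_\pm$, have the same sign, and tend to zero. We choose small $\delta_\pm$ so that they are equal. By the hypothesis on $\beta(u_\pm)$, the points $I_\pm$ are joined by a path in the quadric $\frac12CI\cdot I=\cE$, along which $I=O(\sqrt{|\cE|})$.

Call a point $I_0$ of this path \emph{attained} if $W^u(O^+_{E_+})$ contains, just after a kick, a graph $\psi=\psi_0(I)$ over a neighborhood of $I_0$. The point $I_+$ is attained. Points of such a graph with small $E\ne0$ return to the subtorus $x=0$ after a time $T_1(E)$. They keep the sign of $\dot x$ if $E>0$ and reverse it if $E<0$. They arrive at
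$$
\psi=\psi_0(I)+T_1(E)\,CI+\mathrm{const},\qquad E=\cE-\tfrac12CI\cdot I .
$$
As $E\to0$ we have $T_1\to\infty$ and $|T_1'|/T_1\to\infty$. Since $\cE\ne0$, the direction of $I$ and the value of $E$ are coordinates near $I_0$. So, for either sign of $E$, the map $I\mapsto T_1(E)CI$ is a diffeomorphism onto the far part of an open cone, and the derivative of its inverse tends to zero at infinity. It follows that the returned graph contains graphs over arbitrarily large balls in $\psi$ which converge in $C^1$ to $\{I=I_0\}$. This holds for either direction of motion.

The kick at $o_+$ changes $I$ by $-\kappa$ times a function $C^1$-close to $\nabla\cV$, and $\cV$ has a non-degenerate critical point. So it turns these graphs into graphs over a neighborhood of $I_0$, of a size that is uniform along the path. Hence every point of the path is attained. In particular, $W^u(O^+_{E_+})$ contains graphs converging to $\{I=I_-\}$, with the required sign of $\dot x$. They meet $W^s(O^-_{E_-})$ transversely. This proves property (b) in case (I).

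Consider case (II). We may assume $g(u_+,u_+)>0$. Let $\beta_0$ be the projection of $u_-$ to the orthogonal complement of $u_+$. Then $g(\beta_0,\beta_0)$ has the sign of $g(u_-,u_-)$. For large $N$, take the point of the dual lattice nearest to $Ng(u_+-N^{-2/3}\beta_0,\cdot)$, and let $k$ be the primitive vector proportional to it. Put $U=-1-\cos2\pi k\cdot Q$. As $N\to\infty$,
$$
\ker k\to u_+^\perp,\qquad N^{2/3}\beta(u_+)\to\beta_0,\qquad\beta(u_-)\to\beta_0 .
$$
So $u_-$ is oblique, and $\beta(u_\pm)$ lie in the same component. If $g$ is definite, then $u_+$ is oblique too, and case (I) applies for a fixed large $N$.

Otherwise $c=-1$ for $u_+$, and $b$ is of order $N^{-2/3}$. We use limit (B) for $u_+$ and limit (A) for $-u_-$, with $\delta_-$ chosen to make the energies equal. All estimates are uniform in $N$, for the following reasons. The coordinate frames and the points $o_\pm$ can be chosen to converge, and $T/X$ does not depend on $N$. The period of $U$ is at least $\mathrm{const}/N$, so we can take $\max\chi_\pm=O(N)$. Finally, $\delta_+=O(N^{-4/3})$ and $\delta_-$ is exponentially small in $N^{2/3}$, so that $\delta_\pm\max\chi_\pm\to0$. The argument of case (I) now gives the heteroclinic orbit for a large $N$.

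It remains to multiply $U+W$ by a small constant, which only rescales time and momenta. Proposition \ref{vertex} is proved. $\blacksquare$

\section{The resonant path and proof of the theorem}\label{s6}

Trigonometric polynomials in $(\theta,t)$ with coefficients smooth in $p$ are dense in $C^r$. Let $P_0$ be one of them. Its harmonics define finitely many hypersurfaces $k\cdot\omega(p)+l=0$, with $k\ne0$ and $(k,l)$ primitive. We call them \emph{strong resonances}.

\subsection{The path}

An \emph{edge} is an arc in $B$ that $\omega$ maps onto a straight segment, with a direction $u$ such that $h''(p)^{-1}u\cdot u\ne0$ on the whole arc. The sign of this quantity is the \emph{type} of the edge. At a vertex $p_0$ with rational frequency we put
$$
A=h''(p_0),\qquad\Gamma=\Z^n+\Z\,\omega(p_0),\qquad Q=\theta-\omega(p_0)t\in\R^n/\Gamma .
$$
We denote by $u_+$ and $u_-$ the primitive vectors pointing away from $\omega(p_0)$ along the incoming and the outgoing edge.

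\begin{Lm}\label{path}
There is a simple polygonal path in $\operatorname{int}B$, with rational frequencies at its vertices, that visits $B_1,\dots,B_s$ in this order. It meets the strong resonances only at interior vertices. Each interior vertex either lies on exactly one strong resonance and satisfies the conditions on $k,u_\pm$ in (I), or lies on none and satisfies (II).
\end{Lm}
{\bf Proof}. Take a simple smooth arc through $B_1,\dots,B_s$ that crosses the strong resonances transversely and one at a time. By Assumption \ref{as2}, we may suppose that $h''k\cdot k\ne0$ at the crossings. We work in a thin neighborhood of the arc, which the resonances cut into a sequence of connected cells.

At a crossing, $g$ is non-degenerate on $\ker k$. Choose $\beta\in\ker k$ with $g(\beta,\beta)\neq0$, and attach two short edges with directions $\beta\pm\epsilon_1Ak$. For small $\epsilon_1$ they satisfy (I), and they enter the two adjacent cells. Any two points of a cell are joined by a polygonal path in it, since locally one can move along the vectors of an orthogonal basis. Join the pieces in this way and erase the loops.

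Suppose $h''$ is indefinite and two edges of the same type meet off the resonances. Insert between them a very short edge of the other type, displacing the beginning of the second edge. For at least one of its two orientations the path stays simple. Finally, move the vertices slightly so that their frequencies are rational and, off the resonances, consecutive edges are neither parallel nor orthogonal. This is possible because rational points are dense in each resonant hyperplane and the remaining conditions are open. $\blacksquare$

At a vertex on a strong resonance, the resonant part of $P_0$ is a function $U$ of $k\cdot Q$. By adding a small harmonic with frequency vector $(k,l)$ near the vertex, we make it a wall. This creates no new strong resonance.

\subsection{The additional potential}

Apply Proposition \ref{vertex} at every interior vertex. Along an edge with direction $u$, the class of $\theta-\omega(p)t$ modulo $\Gamma+\R u$ does not depend on $p$. So the wells at the two ends of the edge are functions on the same $(n-1)$-dimensional torus. At the two ends of the path we choose any wells.

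We join the two wells by a smooth family $\cV_p$ of wells for the matrices $h''(p)$. Indeed, $h''(p)$ is non-degenerate on the annihilator of $u$, so its orthogonal bases at the two ends can be joined, up to order and signs. The tube can be narrowed and translated at will. To change the sign of $q_j$, we deform $V(q_j)$ into $V(-q_j)$. We first replace the right half of $V$ by the mirror image of the left half, and then deform the left half. Thus we allow a compact family of profiles, each having the same saddle and a separatrix loop on at least one side.

On the edge we take the potential $\delta(p)\chi_p\cV_p$. Here $\delta(p)>0$ interpolates between the amplitudes at the ends. The factor $\chi_p$ equals the given $\chi_\pm$ near each end, and is deformed linearly to a positive constant while the tube is still close to its initial position. Extend this potential smoothly in $p$ and cut it off outside a thin neighborhood of the edge. If the neighborhood is thin enough, then for $p$ on an adjacent edge this term vanishes on the tube of that edge.

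Let $P_1$ be the sum of these terms and of the walls supplied by case (II), each cut off near its vertex. It is a finite sum of fixed smooth functions with coefficients that can be made arbitrarily small. Hence the functions $P_*=P_0+P_1$ obtained in this way are dense in $C^r$.

\subsection{End of the proof}

Fix $P_*$. Let $P$ be smooth and $C^{r_0}$-close to $P_*$, and let $\eps$ be small. We use the charts of Lemma \ref{normal}.

In a chart centered on an edge, the model Hamiltonian is the sum of a free rotation along $u$ and $n-1$ uncoupled systems with one degree of freedom. Its orbits on the axis with velocity between $u$ and $4u$ are looped. Indeed, one can take a section $q_1=\mathrm{const}$ across the separatrix loop, with $(\vartheta,y)=(\phi,J)$. These orbits form a compact family as the center runs over the path. So they are covered by links with a common threshold $\eta$.

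Choose $M$ so large that the term of order $1/M$ in Lemma \ref{normal} is much smaller than $\eta$. Place centers on each edge, with frequencies spaced by $\sqrt\eps\,u$, up to distance $M\sqrt\eps$ from the vertices. Neighboring charts differ by a Galilean shift along $u$ and by arbitrarily small terms. Thus a KAM torus in the overlap of two links lies in the isolating neighborhood of the second cylinder. By Appendix \ref{nhim} it lies in that cylinder. It separates the boundary tori there, because it is homotopic to them. So Lemma \ref{pass}(i) applies.

Increase $M$ if necessary. By Proposition \ref{vertex}(a), the orbits $O^\pm_E$ at distance about $M\sqrt\eps$ from a vertex then lie in the isolating neighborhood of the nearest edge link. So the two families overlap in the same sense. The parts of the families $O^\pm_E$ up to this distance are compact, and we cover them by finitely many overlapping links independent of $\eps$. The incoming and outgoing families are joined by the heteroclinic orbit of Proposition \ref{vertex}(b), to which Lemma \ref{pass}(ii) applies.

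We conclude that there are $\eps_*\in(0,1]$ and a $C^{r_0}$-neighborhood $\mathcal O$ of $P_*$ with the following property. For $0<\eps<\eps_*$ and smooth $P\in\mathcal O$, there is a finite sequence of links running along the whole path, in which consecutive links are related as in Lemma \ref{pass}. The charts do not depend on $P$. So, for fixed $\eps$, Lemma \ref{generic} shows that (G1) and (G2) hold in all links for a $C^\infty$-residual set of smooth $P\in\mathcal O$.

Take such a $P$. Let $\cA_i$ be the set of points whose past orbits have visited $B_1,\dots,B_i$ in this order. It is open and forward invariant. For small $\eps_*$, links lying over $B_1,\dots,B_s$ occur in this order in our sequence. The set $\cA_1$ covers a link lying over $B_1$. Suppose that $\cA_i$ covers a link over $B_i$. By Lemma \ref{pass} it covers all subsequent links, and in particular one over $B_{i+1}$. An orbit asymptotic to that link enters $B_{i+1}$, so $\cA_{i+1}$ covers it as well. By induction $\cA_s$ is not empty.

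Smooth functions are dense in $C^r$, so the desired orbit exists for a $C^r$-dense set of $P\in\mathcal O$. Its existence is an open condition. It remains to define $\eps_0(P)$ as the supremum of $\eps_*$ over all neighborhoods $\mathcal O$ containing $P$, and as zero if there are none. Theorem \ref{main} is proved. $\blacksquare$

\section{Appendices}

\subsection{Invariant manifolds and foliations}\label{nhim}

On the cylinder of a link, tangent vectors grow at most linearly in time. So the cylinder is normally hyperbolic of every order. We use the following standard results \cite{Fe,HPS,El} for the system (\ref{pert}) with cut-off.

\begin{enumerate}
\item There is an invariant graph $\hat\Lambda$ over the unperturbed cylinder. On it $\dot\phi=\Omega(J)+o(1)$ and $\dot J=o(1)$, in $C^{r_0-3}$ with respect to $(\phi,J)$.
\item Compact pieces of $W^{s,u}$, their fibers and the projections $\pi^{s,u}$ depend continuously on $R$ in the $C^1$ topology.
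\item There is an isolating neighborhood of the cylinder, independent of $R$. A forward orbit staying in it lies on a local stable fiber, and a complete orbit staying in it lies in $\hat\Lambda$.
\item (Inclination lemma, see \cite{Sa}.) Let a disc of dimension $n-1$ in a time slice be transverse to $W^s$ at a point of the fiber of $z$. Then its images contain discs whose $C^1$-distance to the local unstable fiber of the image of $z$ tends to zero.
\end{enumerate}

These results are proved by the graph transform for the sequence of time-one maps. Only the derivatives of $R$ in the phase variables enter, so the estimates do not depend on $a$ and $\tau$. Invariance under (\ref{shifts}) follows from uniqueness. The $C^1$-closeness in the $t$-direction follows from invariance under the flow, since the vector fields are $C^0$-close.

\subsection{Two planar lemmas}

\begin{Lm}\label{planar}
Let $\Delta,\Theta$ be continuous functions on a surface, and let the zero set of $\Delta$ be nowhere dense. Suppose that $(\Delta,\Theta)$ does not vanish on the boundary of a closed disc $\cD$ and has non-zero degree there. Then $Z_0=\cD\cap\overline{\{\Delta>0\}}\cap\overline{\{\Delta<0\}}$ contains a continuum on which $\Theta$ takes both signs.
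\end{Lm}
{\bf Proof}. Each point of $\cD\setminus Z_0$ lies in exactly one of the two closures. Put $\tilde\Delta=\pm\min(1,\operatorname{dist}(\cdot,Z_0))$ accordingly. This function is continuous and vanishes exactly on $Z_0$. It has the sign of $\Delta$ wherever $\Delta\ne0$. So $(\tilde\Delta,\Theta)$ has the same degree.

Suppose the conclusion fails. Then no component of $Z_0$ meets both of the compact sets $Z_0\cap\partial\cD\cap\{\pm\Theta>0\}$. Hence $Z_0$ splits into two disjoint closed sets $Z_\pm$ containing them. Take a continuous $\tilde\Theta$ equal to $\pm1$ on $Z_\pm$. The map $(\tilde\Delta,\tilde\Theta)$ has no zeros in $\cD$. On $\partial\cD$ it is linearly homotopic to $(\tilde\Delta,\Theta)$ without zeros. So the degree is zero, a contradiction. $\blacksquare$

\begin{Lm}\label{flow}
Let a planar Hamiltonian vector field $Z_0$ have a saddle with a separatrix loop. Let $F=\mathrm{id}+\nu Z$ be smooth and area-preserving, with $\nu>0$ and $\|Z-Z_0\|_{C^1}$ small. Then $F$ has a saddle fixed point, whose separatrices are $C^1$-close to those of $Z_0$ on compact arcs. Near a regular point of the loop, the quotient by $F$ contains an annulus with symplectic coordinates $(\vartheta,y)$ in which both separatrices are graphs over $\vartheta$.
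\end{Lm}
{\bf Proof}. The fixed point is the zero of $Z$ near the saddle. The iterate $F^{[1/\nu]}$ is $C^1$-close to the time-one map of $Z_0$, which gives the statement on separatrices.

Let $s$ be the time coordinate in a flow box of $Z_0$. The function $d=s\circ F^{-1}+\nu-s$ is small compared with $\nu$ in $C^1$. Take a smooth step function $\zeta$, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. On the strip between $\{s=0\}$ and its image put $\nu\vartheta=s+\zeta(s/\nu)\,d$. Then $\nu\vartheta$ is $C^1$-close to $s$, and $\vartheta\circ F=\vartheta+1$ near $s=0$. Gluing the sides of the strip by $F$ gives an annulus. Both separatrices become closed curves in it, transverse to the levels of $\vartheta$. Define $y$ by integrating the area form along these levels. $\blacksquare$

\subsection{Normal form along the path}

\begin{Lm}\label{normal}
Let $p_*$ be a point of the path and $A=h''(p_*)$. There are canonical coordinates $(Q,Y)$, independent of $P$, with time $\sqrt\eps\,t$, in which $H_\eps$ takes the form $K+R$ with the following estimates for bounded $Y$.

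(i) If $p_*$ is an interior vertex, then $K$ is the Hamiltonian of Proposition \ref{vertex} and
$$
\|R\|_{C^{r_0}}\le\mathrm{const}\,\big(\sqrt\eps+\|P-P_*\|_{C^{r_0}}\big).
$$

(ii) If $p_*$ is at distance at least $M\sqrt\eps$ from the vertices, $M\ge1$, then on the tube $K=\frac12AY\cdot Y+\bar\delta(p_*)\cV_{p_*}$, with $\bar\delta$ positive and continuous on the closed edge, and
$$
\|R\|_{C^{r_0}}\le\mathrm{const}\,\big(M^{-1}+\sqrt\eps+\|P-P_*\|_{C^{r_0}}\big).
$$
The constant in (ii) does not depend on $p_*$ and $M$.

In both cases the links have the periodicity (\ref{shifts}), with $L$ independent of $\eps$ and $\tau=O(\sqrt\eps)$.
\end{Lm}
{\bf Proof}. Put $p=p_*+\sqrt\eps\,Y$ and $\theta=Q+\omega(p_*)t$. In the time $\sqrt\eps\,t$ the Hamiltonian is
$$
\tfrac12AY\cdot Y+P_*(\theta,p_*,t)+O\big(\sqrt\eps+\|P-P_*\|_{C^{r_0}}\big).
$$
Let $\tilde P$ be the difference between $P_*(\theta,p_*,t)$ and the potential of $K$, with its constant part removed. We solve
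$$
(\omega(p_*)\cdot\partial_\theta+\partial_t)S=-\tilde P .
$$
At a vertex, $\tilde P$ is a finite sum of non-resonant harmonics of $P_0$, so $S$ is a fixed smooth function.

On an edge, let $d$ be the distance from $p_*$ to the vertices. By Lemma \ref{path}, the non-constant harmonics of $P_0$ have frequencies at least $\mathrm{const}\cdot d$. Each remaining term of $\tilde P$ on the tube is a function of $\theta-\omega(p_0)t$, where $p_0$ is an end of the edge, and has zero average along $u$. On such a function the operator is the derivative along $\omega(p_*)-\omega(p_0)$, which is a multiple of $u$ of size comparable to $d$. Hence $S=O(1/d)$, together with its derivatives up to any fixed order.

The substitution $Y\mapsto Y+\sqrt\eps\,\partial_\theta S$ removes $\tilde P$. It produces an error $O(\sqrt\eps)$ in case (i) and $O(\sqrt\eps/d)$ in case (ii).

Finally, the integer translations of $(\theta,t)$ that preserve a lifted axis form a lattice of rank two. In the new coordinates they translate $Q$ along $u$, and the time by multiples of a number of order $\sqrt\eps$. At a vertex the translations of $Q$ belong to $\Gamma$. On an edge, $K$ is invariant under all translations along $u$. This gives (\ref{shifts}). $\blacksquare$

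\end{document}
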